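\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ep}{\epsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ho}{\hat{\omega}}

\begin{document}

\title[The Karlin--Altschul Formula with Gaps]
{The Karlin--Altschul Formula for Local Alignment with Gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{local alignment, Gumbel law, Poisson approximation, superadditivity}
\subjclass[2020]{Primary 60F05; Secondary 60F10, 60K35, 92D20}

\begin{abstract}
We consider the best local alignment score $M_{m,n}$ of two random words of lengths $m$ and $n$, with integer similarity scores and a fixed affine gap penalty. It is shown that throughout the logarithmic phase there are $K,\lambda,\eta>0$ such that $P(M_{m,n}\geq x)\sim 1-\exp(-Kmne^{-\lambda x})$ for $x\ll m,n\leq e^{(\eta-\ep)x}$. The conjectured Gumbel law for $M_{n,n}$ holds if $2\eta>\lambda$ and fails if $2\eta<\lambda$.
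\end{abstract}
\maketitle

\section{Introduction} \label{S:intro}
When two biological sequences are compared, the score of their best local alignment \cite{SW81} is judged against what unrelated random sequences would achieve. For i.i.d.~words of lengths $m$ and $n$, this score $M_{m,n}$ is believed to obey the Karlin--Altschul formula
\begin{equation} \label{KA}
  P(M_{m,n}\geq x)\approx 1-\exp\left(-Kmne^{-\lambda x}\right),
\end{equation}
which for $m=n$ is a Gumbel law centered near $(2/\lambda)\log n$. The significance levels reported by BLAST \cite{A97} are based on it. For alignments without gaps, \eqref{KA} was put forward in \cite{KA90} and proved by Dembo, Karlin and Zeitouni \cite{DKZ94}, under an entropy condition which keeps one unusual stretch of either word from matching many stretches of the other. The alignments used in practice have gaps, however, and for these the formula has rested on simulation and on clumping heuristics \cite{WV94,AG96,ABOH01}.

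The rigorous results which allow gaps are of two kinds. For fixed penalties, Arratia and Waterman \cite{AW94} found a transition between linear and logarithmic growth of $M_{n,n}$. In the logarithmic phase there is a strong law \cite{Zh95,Ch05}, and the exponential rate $\lambda$ of the tail has been identified \cite{GY04,Ch05}, but not the factor in front of the exponential. Approximations which include this factor were obtained by Neuhauser \cite{Ne94} with the number of gaps restricted, and by Siegmund and Yakir \cite{SY00} with the number restricted or with the cost of opening a gap growing with $x$. Under a fixed affine penalty one expects the number of gaps to be of order $x$, and to our knowledge \eqref{KA} has not been proved for any such penalty.

We prove it here in the whole logarithmic phase, and find the range of $m$ and $n$ in which it is valid. One step of the method has a parallel in Alexander's work \cite{Al11} on rates of convergence in directed first passage percolation. A union bound over skeletons whose sites are about $n$ apart ordinarily costs entropy of order $\log n$ per site. In \cite{Al11} this is reduced to order $\log\log n$ outside a sparse set of exceptional sites, and skeletons with many exceptional sites are ruled out separately. We use a similar reduction to show that a high-scoring alignment is very unlikely to have a disjoint rival.

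The model is as follows. Let $X_i,Y_i$, $i\in\ZZ$, be i.i.d.~letters from a finite alphabet $\mA$, with a law $p$ of full support. Let $s:\mA^2\to\ZZ$ be symmetric, and let $\Delta\geq0$, $\delta\geq1$ be integers. We assume throughout that
\begin{equation} \label{similar}
\begin{gathered}
  s(a,a)>0,\qquad 2s(a,b)<s(a,a)+s(b,b)\quad\text{for } a\neq b,\\
  \gcd\big(\{\Delta,\delta\}\cup\{s(a,a):a\in\mA\}\big)=1.
\end{gathered}
\end{equation}
The first line says that $s$ measures similarity, and the second excludes periodicity. A \emph{path} is a finite sequence of sites of $\ZZ^2$, its \emph{vertices}, with steps of form $(1,1)$, $(j,0)$ or $(0,j)$, $j\geq1$. A \emph{diagonal step} ending at $(i,j)$ scores $s(X_i,Y_j)$, and a \emph{gap} $(j,0)$ or $(0,j)$ scores $-\Delta-\delta j$. The score $S(\pi)$ of a path is the sum over its steps. For $u\leq v$ coordinatewise, let $S(u,v)$ be the largest score of a path from $u$ to $v$, and let
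\[
  M_{m,n}=\max\{S(u,v):0\leq u\leq v\leq(m,n)\}.
\]
By superadditivity the limits
\[
  \mu=\lim_n\frac{ES(0,(n,n))}{n},\qquad
  \Lambda(\theta)=\lim_n\frac1n\log Ee^{\theta S(0,(n,n))}\quad(\theta\geq0)
\]
exist and are suprema. The \emph{logarithmic phase} is the case $\mu<0$. There $\Lambda$ has a unique positive zero (see Lemma \ref{basic}), which we call $\lambda$. Our result is the following.

\begin{theorem} \label{main}
Suppose $\mu<0$. There exist $K,\eta>0$ such that the following hold as $x\to\infty$ through the integers, with $m/x\to\infty$ and $n/x\to\infty$.
\begin{itemize}
\item[(i)] If $\limsup x^{-1}\log\max(m,n)<\eta$, then
\[
  P(M_{m,n}\geq x)\sim1-\exp\left(-Kmne^{-\lambda x}\right).
\]
\item[(ii)] If $\liminf x^{-1}\log\max(m,n)>\eta$, then $P(M_{m,n}\geq x)=o(mne^{-\lambda x})$.
\end{itemize}
Further, if $\theta>0$ satisfies
\begin{equation} \label{criterion}
  \max_a Ee^{\theta s(a,Y_1)}+2\sum_{j\geq1}e^{-\theta(\Delta+\delta j)}<1,
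\end{equation}
then $\mu<0$ holds automatically, and $\eta\geq\theta$.
\end{theorem}

Taking $x=(2/\lambda)\log n+O(1)$ and using monotonicity in $x$, we obtain for $2\eta>\lambda$ the Gumbel law
\begin{equation} \label{gumbel}
  \sup_{x\in\ZZ}\left|P(M_{n,n}<x)-\exp\left(-Kn^2e^{-\lambda x}\right)\right|\to0.
\end{equation}
For $2\eta<\lambda$ we obtain instead that $M_{n,n}-(2/\lambda)\log n\to-\infty$ in probability. The condition $2\eta>\lambda$ is the counterpart of the entropy condition in \cite{DKZ94}. The boundary case $2\eta=\lambda$ is left open.

If \eqref{criterion} holds and $Ee^{2\theta s(X_1,Y_1)}>1$, then $\Lambda(2\theta)>0$, so $\lambda<2\theta\leq2\eta$. As an example take four equally likely letters and the standard BLASTN scores: $+2$ for a match, $-3$ for a mismatch, $\Delta=5$, $\delta=2$. At $\theta=1/2$ the left side of \eqref{criterion} is less than $0.95$, while $Ee^{s(X_1,Y_1)}>e^2/4>1$, so \eqref{gumbel} holds. The usual protein scores (BLOSUM62 with $\Delta=11$, $\delta=1$) satisfy \eqref{similar}, but we have not verified the inequalities $\mu<0$ and $2\eta>\lambda$ for them.

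\section{Proof of Theorem \ref{main}} \label{S:proof}
A union bound over endpoints loses a power of $x$ in \eqref{KA}. To reach a constant we need a kind of renewal structure along a high-scoring path, and for this we must know that the path is not accompanied by a second one. We will show that if it were, then pasting short words into $X$ and $Y$, at a skeleton of $k$ sites spaced about $n$ apart on the path, would create more high-scoring configurations than $\Lambda(\lambda)=0$ permits. The choice of skeleton gains a factor of about $n^k$. But one outcome may arise from several skeletons, and there are about $n^{2k}$ skeletons in the plane. The purpose of entropy reduction is to replace $n^{2k}$ here by $n^{\ep k}$.

Throughout, $C$ and $c$ are positive constants whose values may change. Distances are in the sup norm, and the \emph{length} of a path from $u$ to $u+v$ is $|v|=v_1+v_2$. Two paths are \emph{disjoint} if they have no diagonal step in common. The central estimate is the next theorem. Its proof, and those of the three lemmas in this section, are in Section \ref{S:lemmas}.

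\begin{theorem} \label{gap}
For each $A\geq1$ there exist $C,c$ such that for all $x\geq1$,
\[
  P\big([0,Ax]^2\text{ contains two disjoint paths, each of score}\geq x\big)\leq Ce^{-(\lambda+c)x}.
\]
\end{theorem}

Let $Z_\theta(v)=Ee^{\theta S(0,v)}$ and $Z=Z_\lambda$.

\begin{lemma} \label{basic}
The function $\Lambda$ has a unique positive zero $\lambda$; it is negative on $(0,\lambda)$ and positive on $(\lambda,\infty)$. For all $v\geq0$ and $\ell\geq1$,
\[
  Z_\theta(v)\leq e^{|v|\Lambda(\theta)/2},\qquad
  \sum_{|v|=\ell}Z(v)\geq c,\qquad Z(\ell,\ell)\geq c\ell^{-2}.
\]
\end{lemma}

In particular $Z(v)\leq1$, and for some $\ep_0>0$,
\begin{equation} \label{tails}
\begin{gathered}
  P(S(0,v)\geq x)\leq e^{-\lambda x},\qquad P(S(0,v)\geq0)\leq e^{-c|v|},\\
  E\big[e^{\lambda S(0,v)};S(0,v)\leq\ep_0|v|\big]\leq e^{\lambda\ep_0|v|/2}Z_{\lambda/2}(v)\leq e^{-c|v|}.
\end{gathered}
\end{equation}
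Hence $S(u,\cdot)$ and $S(\cdot,v)$ a.s.~have finitely many maximizers. Let $u^+$ be the lexicographically least maximizer of $S(u,\cdot)$, and $v^-$ the lexicographically greatest maximizer of $S(\cdot,v)$. We call $(u,v)$ a \emph{peak} if $u^+=v$ and $v^-=u$. By superadditivity,
\begin{equation} \label{hered}
  w^+=u^+\quad\text{for every vertex $w$ of an optimal path from $u$ to $u^+$},
\end{equation}
and likewise for $v^-$. So optimal paths for distinct peaks are disjoint. Let $\rho(x)$ be the probability that a peak of score at least $x$ starts at $0$.

\begin{lemma} \label{intensity}
For some $K\geq0$ we have $\rho(x)=Ke^{-\lambda x}+O(e^{-(\lambda+c)x})$.
\end{lemma}

Let $D=Ax$, with the integer $A$ so large that $\sum_{|v|>D}P(S(0,v)\geq0)\leq Ce^{-3\lambda x}$. Call $u$ \emph{bad} if the box of radius $6D$ about $u$ contains two disjoint paths of score at least $x$, or contains an endpoint of a path with nonnegative score and length exceeding $D$. By Theorem \ref{gap},
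\begin{equation} \label{bad}
  P(u\text{ is bad})\leq Ce^{-(\lambda+c)x}.
\end{equation}
Suppose $S(u,v)\geq x$ and $u$ is not bad. Among the $(u',v')$ in the box which maximize $S(u',v')$, take one with $v'-u'$ lexicographically least. Optimal paths for $(u,v)$ and $(u',v')$ share a step, so $u'$ and $v'$ are within $2D$ of $u$. Then $(u')^+$ and $(v')^-$ lie in the box, so $(u',v')$ is a peak. Thus
\begin{equation} \label{nearpeak}
\begin{gathered}
  \text{if $S(u,v)\geq x$ and $u$ is not bad, then a peak}\\
  \text{of score at least $x$ starts within $2D$ of $u$.}
\end{gathered}
\end{equation}
If $K=0$, this and \eqref{bad} give $P(S(0,v)\geq x)\leq Ce^{-(\lambda+c)x}$ uniformly in $v$. Then $\Lambda(\lambda+c/2)\leq0$, contrary to Lemma \ref{basic}. Therefore $K>0$.

Define \emph{local peaks} in the same way as peaks, but maximizing only over paths of length at most $D$. Let $\xi_u$ indicate that a local peak of score at least $x$ starts at $u$. It depends only on the $X_i$ with $|i-u_1|\leq D$ and the $Y_j$ with $|j-u_2|\leq D$. Peaks and local peaks coincide if they start within $2D$ of a site which is not bad, so $E\xi_u\sim Ke^{-\lambda x}$. Let $Q=[0,m]\times[0,n]$ and $\mE=Kmne^{-\lambda x}$. Only $o(mn)$ sites are within $2D$ of the boundary of $Q$, so by \eqref{bad} and \eqref{nearpeak},
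\begin{equation} \label{declump}
  P(M_{m,n}\geq x)=P\Big(\sum_{u\in Q}\xi_u>0\Big)+o(\mE).
\end{equation}

Distant $\xi_u$ are dependent when they use the same letters of one word, and the constant $\eta$ measures this dependence. By a \emph{pair} we mean a pair $z=(\bx,\by)$ of finite words. Its \emph{size} is the vector $v$ of their lengths, $p(z)$ is the product of the probabilities of all its letters, and $S(z)$ is the value of $S(0,v)$ when $X_1X_2\cdots$ and $Y_1Y_2\cdots$ begin with $\bx$ and $\by$. Let $p_*=\min_ap(a)$ and
\[
  W(z)=p(z)e^{\lambda S(z)},
\]
\[
  \Theta(z)=-\log\max_{t=0,1,\dots}\ p_*^t\,P\big(S(\bx,Y_1\cdots Y_j)\geq S(z)-t\text{ for some }j\geq0\big).
\]
Roughly, $e^{-\Theta(z)}$ is the chance that a fresh word matches $\bx$ as well as $\by$ does.

\begin{lemma} \label{lln}
The sums $\sum_{z:S(z)=y}W(z)$ are bounded in $y\in\ZZ$. There exists $\eta\geq0$ such that for each $\ep>0$, the contribution from pairs with $|\Theta(z)-\eta y|>\ep y$ tends to $0$ as $y\to\infty$.
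\end{lemma}

When $\xi_0=1$, let $z_0$ be the pair spanned by the local peak at $0$. Summing over $y\geq x$ with weights $e^{-\lambda y}$, we obtain for each $\ep>0$
\begin{equation} \label{typical}
  P\big(\xi_0=1,\ |\Theta(z_0)-\eta x|>\ep x\big)=o(e^{-\lambda x}).
\end{equation}
Since $W$ is symmetric, this also holds with the two words of $z_0$ interchanged.

Let $q=P(\sup_vS(0,v)\geq x\mid X)$. By \eqref{tails}, $Eq\leq Cx^2e^{-\lambda x}$. A shortfall of $t$ in the score is made up if the next $t$ letters of $Y$ copy those of $X$, so
\begin{equation} \label{qlower}
  q\geq e^{-\Theta(z_0)}\quad\text{when }\xi_0=1.
\end{equation}
Up to an error $O(e^{-3\lambda x})$, $Eq^2$ is the probability that paths of score at least $x$ and length at most $D$ start from both $0$ and $(0,D)$. Such paths are disjoint. So by Theorem \ref{gap}, \eqref{typical} and \eqref{qlower},
\[
  Ce^{-(\lambda+c)x}\geq Eq^2\geq E(q\xi_0)\geq(K-o(1))e^{-(\lambda+\eta+\ep)x}
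\]
for every $\ep>0$, which shows $\eta>0$.

Suppose next that \eqref{criterion} holds. Summing over all paths from $0$, one step at a time, we get $\sum_ve^{c|v|}E(e^{\theta S(0,v)}\mid X)\leq C$ for small $c$. Jensen's inequality then gives $\mu<0$. Also $q\leq Ce^{-\theta x}$, so $\eta\geq\theta$ by \eqref{typical} and \eqref{qlower}.

We turn to (i). Fix $\eta'$ with $\limsup x^{-1}\log\max(m,n)<\eta'<\eta$. The \emph{type} of a local peak $(0,v)$ is $(v_1,S(0,v))$; there are at most $Cx^2$ types. Given $X$, call a type rare if its conditional probability is less than $x^{-3}E(\xi_0\mid X)$. The probability that $\xi_0=1$ with a rare type is at most $Cx^{-1}E\xi_0$. On the other hand, the conditional probability of the type which occurs is at most $e^{-\Theta(z_0)}$. So by \eqref{typical},
\[
  P\big(\xi_0=1,\ E(\xi_0\mid X)>e^{-\eta'x}\big)=o(e^{-\lambda x}),
\]
and the same holds for $Y$. Let $\xi_u'=\xi_u$ if $E(\xi_u\mid X)$ and $E(\xi_u\mid Y)$ are both at most $e^{-\eta'x}$, and $\xi_u'=0$ otherwise. Then $E\xi_u'\sim Ke^{-\lambda x}$, $E\xi_u'\leq e^{-\eta'x}$, and \eqref{declump} remains true for $\xi'$.

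Let $N_u$ be the set of $v\in Q$ with $|v_1-u_1|\leq2D$ or $|v_2-u_2|\leq2D$. Since $\xi_u'$ is independent of $\{\xi_v':v\notin N_u\}$, the Chen--Stein bound \cite[Theorem 1]{AGG89} says that
\begin{align} \label{stein}
  \Big|P\Big(\sum_{u\in Q}\xi_u'=0\Big)&-\exp\Big(-\sum_{u\in Q}E\xi_u'\Big)\Big| \notag\\
  &\leq\sum_{u\in Q}\sum_{v\in N_u}E\xi_u'E\xi_v'+\sum_{u\in Q}\sum_{v\in N_u\setminus\{u\}}E(\xi_u'\xi_v').
\end{align}
If $v\neq u$ is within $2D$ of $u$, then $\xi_u\xi_v=1$ forces $u$ to be bad. If $|v_2-u_2|>2D$, then $\xi_u$ and $\xi_v$ are conditionally independent given $X$, so $E(\xi_u'\xi_v')\leq e^{-\eta'x}E\xi_u$. The case $|v_1-u_1|>2D$ is symmetric. Hence \eqref{stein} is at most
\[
  C\mE\left(D^2e^{-cx}+D(m+n)e^{-\eta'x}\right)=o(\mE),
\]
and $P(M_{m,n}\geq x)=1-e^{-\mE}+o(\mE)$. This proves (i) when $\mE$ is bounded. If $\mE\to\infty$, we apply that case at a level $x'\geq x$ for which $Kmne^{-\lambda x'}\in[t,te^\lambda]$, noting that $x'=O(x)$, and then let $t\to\infty$.

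For (ii) we may assume $n\geq m$. By \eqref{declump}, \eqref{typical} and \eqref{qlower}, $P(M_{m,n}\geq x)$ is at most $o(\mE)$ plus the probability that one of $m+1$ translates of $X$ has $q\geq e^{-(\eta+\ep)x}$. By Markov's inequality the latter is at most $Cmx^2e^{(\eta+\ep-\lambda)x}$, which is $o(\mE)$ for small $\ep$. Theorem \ref{main} follows.

\section{Proofs of Lemmas and Theorem \ref{gap}} \label{S:lemmas}
We refer to the positions in the first word as \emph{columns} and to those in the second as \emph{rows}. The \emph{trace} of a path is obtained by breaking each step into unit steps, a diagonal step becoming a horizontal step followed by a vertical one. A path can be \emph{cut} at any site of its trace, by splitting a gap or by replacing a diagonal step with two gaps. This changes the score by at most $C$ and creates no diagonal steps. The same is true when a row or column is deleted.

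\begin{proof}[Proof of Lemma \ref{basic}]
Changing one letter changes $S(0,v)$ by at most $C$, so the bounded differences inequality gives $\Lambda(\theta)\leq\mu\theta+C\theta^2$. Also $\Lambda$ is convex, $\Lambda(0)=0$, and $\Lambda(\theta)\geq\theta+2\log p_*$. This gives the first assertion. By symmetry, superadditivity and independence,
\begin{equation} \label{reflect}
  Z_\theta(v)^2=Z_\theta(v_1,v_2)Z_\theta(v_2,v_1)\leq Z_\theta(|v|,|v|)\leq e^{|v|\Lambda(\theta)}.
\end{equation}
Cutting an optimal path into pieces of length $\ell$ gives $Z(k\ell,k\ell)\leq(C\sum_{|v|=\ell}Z(v))^{2k}$. Since $\Lambda(\lambda)=0$, the sum is at least $1/C$. One of its terms is then at least $c/\ell$, and \eqref{reflect} gives the last bound.
\end{proof}

The proof of Theorem \ref{gap} requires four lemmas. For nonnegative functions of finitely many letters, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ denote the inner product and norm for counting measure. A \emph{kernel of size $L$} is a nonnegative function $H$ on pairs of size $(L,L)$, and $\|H\|_\op$ is its operator norm as a matrix indexed by the two words. Both norms are monotone, and are multiplicative under tensor products. Let $V_L$ be the kernel $W^{1/2}$ of size $L$. Then $\|V_L\|\leq1$ and $V_L\otimes V_{L'}\leq V_{L+L'}$.

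\begin{lemma} \label{split}
Let a finite set of positions be partitioned into groups, and let $G$ be a product of nonnegative functions, one for each group. Let $I_1,J_1,\dots,I_j,J_j$ be disjoint sets of positions such that for each $i$, no group meets both $I_i$ and $J_i$. Suppose the number of groups meeting $I_i\cup J_i$ averages at most $10$ over $i$. Let $F=F_0\prod_iH(z_{I_i},z_{J_i})$, where $H$ is a nonzero kernel and $F_0\geq0$ depends on the remaining positions. Then
\[
  \langle F,G\rangle\leq\|F\|\,\|G\|\left(\|H\|_\op/\|H\|\right)^{j/1024}.
\]
\end{lemma}

\begin{proof}
Color the groups red or blue by fair coin tosses, and call $i$ split if $I_i$ is all red and $J_i$ is all blue. By Jensen's inequality, some coloring splits at least $2^{-10}j$ indices. As $G$ is a red function times a blue one, $\langle F,G\rangle$ is at most $\|G\|$ times the operator norm of $F$, viewed as a matrix indexed by the red and the blue letters. This matrix is a tensor product. Each split factor has operator norm $\|H\|_\op$, and each other factor has operator norm at most its $\ell^2$ norm.
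\end{proof}

We now describe the pasting. From here on $n$ denotes a large real number, unrelated to $M_{m,n}$. Let $B$ and $H$ be nonzero kernels of sizes $N\geq n$ and $L$, and let $k=\lfloor N/n\rfloor$. Suppose that for each $z$ with $B(z)>0$ we are given a path $\pi(z)$ in $[0,N]^2$ with at least $\zeta N$ diagonal steps. A \emph{skeleton} $\Gamma$ is a sequence of $k$ sites of $[0,N)^2$, strictly increasing in both coordinates. Inserting $L$ columns and $L$ rows at each site turns the sites into $k$ \emph{squares} in $[0,N+kL]^2$. Given $\Gamma$, a pair $z'$ of size $(N+kL,N+kL)$ is equivalent to the pairs $z_1,\dots,z_k$ in the squares together with the pair $z$ which remains when these are deleted. Let
\[
  F_\Gamma(z')=B(z)H(z_1)\cdots H(z_k)
\]
if every site of $\Gamma$ is the start of a diagonal step of $\pi(z)$, and $F_\Gamma(z')=0$ otherwise. Let $F=\max_\Gamma F_\Gamma$. A square of a second skeleton $\Gamma'$ is \emph{stray} relative to $\Gamma$ if no square of $\Gamma$ shares both a row and a column with it.

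\begin{lemma} \label{paste}
Let $\zeta>0$ and $0<\ep<1/3$, and let $n$ be sufficiently large, depending on $\zeta$ and $\ep$. Suppose $L\leq(\log n)^2$, $\|B\|^2\geq2^{-k}$, and
\begin{equation} \label{orth}
  \langle F_\Gamma,F_{\Gamma'}\rangle\leq n^{-4k}\|H\|^{2k}
\end{equation}
whenever $\Gamma'$ has more than $\ep k$ stray squares relative to $\Gamma$. Then $\|F\|^2\geq n^{(1-3\ep)k}\|H\|^{2k}$.
\end{lemma}

\begin{proof}
We have $nk\leq N\leq2nk$, $N+kL\leq3nk$, and
\[
  \Sigma:=\sum_\Gamma\|F_\Gamma\|^2\geq\binom{\lceil\zeta N\rceil}{k}\|B\|^2\|H\|^{2k}\geq(\zeta n/2)^k\|H\|^{2k}.
\]
Call two skeletons close if each has at most $\ep k$ stray squares relative to the other. A skeleton is determined by the lower left corners of its squares. Given $\Gamma$, the corners of the squares which are not stray lie in a fixed set of at most $4L^2k$ sites. The stray corners are determined by their set of first coordinates and their set of second coordinates. So the number of skeletons close to $\Gamma$ is at most
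\begin{equation} \label{reduced}
  \mN=(4eL^2)^k(3en/\ep)^{2\ep k}.
\end{equation}
This is the entropy reduction: an ordinary site costs $O(\log\log n)$, and only a stray one costs $O(\log n)$.

In $\|\sum_\Gamma F_\Gamma\|^2$, the close skeletons contribute at most $\mN\Sigma$. There are at most $(2en)^{2k}$ skeletons, so by \eqref{orth} the other terms contribute at most $(2e)^{4k}\|H\|^{2k}\leq\Sigma$. Hence
\[
  \Sigma\leq\Big\langle F,\sum_\Gamma F_\Gamma\Big\rangle\leq\|F\|(2\mN\Sigma)^{1/2}.
\]
Thus $\|F\|^2\geq\Sigma/(2\mN)$, which gives the claim.
\end{proof}

The first application shows that under the weight $W$, the two words are far from independent. Let
\[
  \kappa=\sum_ap(a)e^{\lambda s(a,a)/2}>1,\qquad\tilde p(a)=\kappa^{-1}p(a)e^{\lambda s(a,a)/2}.
\]
Define the \emph{cost} of a path to be half the sum of $s(a,a)$ over the letters it spans in both words, minus its score. By \eqref{similar} a match costs nothing, a mismatch costs at least $1/2$, and a gap costs at least its length. In particular, for a word $\bw$ of length $R$,
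\begin{equation} \label{twin}
  V_R(\bw,\bw)=\kappa^R\tilde p(\bw).
\end{equation}

\begin{lemma} \label{opnorm}
For all sufficiently large $\ell$ we have $\|V_\ell\|_\op\leq e^{-c\ell}$.
\end{lemma}

\begin{proof}
Suppose not. Then along some sequence $N\to\infty$ there are nonnegative unit vectors $f,g$ with $\langle V_N,f\otimes g\rangle=e^{-o(N)}$. Writing the product of $V_N$ and $f\otimes g$ as their minimum times their maximum, we see that $\min(V_N,f\otimes g)$ has norm $e^{-o(N)}$. Let $B$ be this minimum, restricted to $\{S(z)>2\ep_0N\}$. By \eqref{tails} we still have $\|B\|=e^{-o(N)}$. Let $\pi(z)$ be an optimal path from $0$ to $(N,N)$. It has at least $\zeta N$ diagonal steps, where $\zeta=2\ep_0/\max s$.

Call a number $r$ \emph{attainable} if for some $L$, some kernel $H\leq V_L$ has $0<\|H\|_\op<1$ and $\|H\|^2=\|H\|_\op^r$. Since $\|H\|\leq1$, attainable numbers are nonnegative. The quantities \eqref{twin} sum to $\kappa^R$ and take at most $(R+1)^{|\mA|}$ values. So for large $R$, some value $a$ is taken by $j$ words, with $ja>1$. The restriction $H$ of $V_R$ to these $j$ pairs $(\bw,\bw)$ has
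\[
  1\geq\|H\|^2=ja^2>a=\|H\|_\op.
\]
Thus some $r_0<1$ is attainable. Put $\ep=(1-r_0)/5$ and $t=\ep/8192$. We will show that if $r\leq r_0$ is attainable, then so is some $r'\leq r-\ep t$. Iterating this gives a contradiction.

Let $H$ attain $r$, write $\|H\|_\op=e^{-b}$, and put $n=e^{tb}$. After replacing $H$ with a high tensor power, $n$ is as large as we wish and $L\leq(\log n)^2$. Then take $N$ large. Note that $\|H\|_\op/\|H\|\leq e^{-b/2}$. To check \eqref{orth}, bound $F_\Gamma$ by $f\otimes g\otimes H^{\otimes k}$, whose groups are the two words of $z$ and the squares of $\Gamma$. Bound $F_{\Gamma'}$ by $B\otimes H^{\otimes k}$. A stray square of $\Gamma'$ meets at most six groups, and no group meets both its columns and its rows. So Lemma \ref{split} gives
\[
  \langle F_\Gamma,F_{\Gamma'}\rangle\leq\|H\|^{2k}e^{-b\ep k/2048}=n^{-4k}\|H\|^{2k}.
\]
By Lemma \ref{paste},
\begin{equation} \label{HSlower}
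  \|F\|^2\geq\exp\big(-kb(r-(1-3\ep)t)\big).
\end{equation}
Also $F\leq V_{N+kL}$, since optimal paths for the $z_i$ can be spliced into $\pi(z)$.

To bound $\|F\|_\op$, let $f',g'$ be nonnegative unit vectors. Write $\Gamma_1,\Gamma_2$ for the sets of first and second coordinates of $\Gamma$. Let $f_{\Gamma_1}(\bx)$ be the $\ell^2$ norm of $f'$ over all ways of inserting $k$ words of length $L$ into $\bx$ at $\Gamma_1$. Then $f_{\Gamma_1}$ is a unit vector, so $\bar f=(\sum_{\Gamma_1}f_{\Gamma_1}^2)^{1/2}$ has $\|\bar f\|^2=\binom Nk$. Define $g_{\Gamma_2}$ and $\bar g$ similarly. Among the skeletons allowed by $\pi(z)$, each of $\Gamma_1$ and $\Gamma_2$ determines $\Gamma$. Hence by the Cauchy--Schwarz inequality,
\begin{align*}
  \langle F,f'\otimes g'\rangle
  &\leq e^{-bk}\sum_{z=(\bx,\by)}B(z)\sum_{\Gamma\text{ allowed}}f_{\Gamma_1}(\bx)g_{\Gamma_2}(\by)\\
  &\leq e^{-bk}\langle B,\bar f\otimes\bar g\rangle\leq e^{-bk}\binom Nk\leq\exp\big(-kb(1-(1+\ep)t)\big).
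\end{align*}
With \eqref{HSlower} and $r\leq1-5\ep$, this shows that $F$ attains some
\[
  r'\leq\frac{r-(1-3\ep)t}{1-(1+\ep)t}\leq r-\ep t. \qedhere
\]
\end{proof}

For the second application we need pairs of substantial weight which leave no room for two good paths. For large $\ell$ let
\[
  R=2\lfloor\ell^{1/2}\rfloor\ell,\qquad T=\ell^{5/4},\qquad L=4\ell^2+R.
\]
We view a pair $z$ of size $(L,L)$ as a concatenation of \emph{blocks} of size $(\ell,\ell)$, lying along the main diagonal, and let $S_0(z)$ be the sum of $S$ over the blocks. The middle $R/\ell$ blocks are \emph{central}, as are the $R$ steps of the main diagonal within them. There are $2\ell$ other blocks on each side. We call $z$ a \emph{bottleneck} if its two words agree in the central blocks, and every path from $0$ to $(L,L)$ of score at least $S_0(z)-T$ uses more than $3R/4$ central steps.

A path \emph{misses} a block if its trace avoids the block's closed square, and \emph{meets} it otherwise. In the first case, the trace lies in the block's closed column range and in its closed row range during disjoint intervals of time. So with at most one cut, made in one of these ranges, we can ensure that no piece of the path spans both a column and a row of the block.

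\begin{lemma} \label{bottle}
Let $H_\ell(z)=(p(z)e^{\lambda S_0(z)})^{1/2}$ for bottlenecks $z$, and $H_\ell(z)=0$ otherwise. Provided $\ell$ is large, $\|H_\ell\|^2\geq e^{-CR}$.
\end{lemma}

\begin{proof}
Choose the noncentral blocks $z_i$ independently with law $W/Z(\ell,\ell)$. Fill the central blocks with $(\bw,\bw)$, where $\bw$ is i.i.d.~with law $\tilde p$. By \eqref{twin} and Lemma \ref{basic}, each outcome $z$ has probability at most $e^{CR}p(z)e^{\lambda S_0(z)}$. So it suffices to show that $z$ is a bottleneck with probability tending to $1$.

A \emph{division} $\sigma$ consists of a possibly empty run of central blocks, to be discarded, and a decomposition of the remaining pair into at most $R/\ell+2$ consecutive pairs $z_j^\sigma$, none containing both copies of a letter of $\bw$. There are at most $L^{CR/\ell}$ divisions. Let $R_\sigma$ be the number of letters of $\bw$ retained. Let $U_\sigma$ be $\sum_jS(z_j^\sigma)$ minus the sum of $S$ over the retained blocks. By \eqref{twin},
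\[
  Ee^{\lambda U_\sigma/2}=Z(\ell,\ell)^{-4\ell}\kappa^{-R_\sigma}\sum\prod_iW(z_i)^{1/2}\prod_jW(z_j^\sigma)^{1/2},
\]
the sum being over the letters of the $z_i$ and the retained letters of $\bw$. Each of these variables appears in exactly two factors. A sum of this kind is at most the product of the $\ell^2$ norms of the factors, by Finner's inequality \cite{Fi92} (repeated Cauchy--Schwarz), so here it is at most $1$. Since $\ell\log\ell=o(T)$, with probability tending to $1$ we have
\begin{equation} \label{division}
  U_\sigma\leq T-2\lambda^{-1}R_\sigma\log\kappa\quad\text{for every }\sigma.
\end{equation}
Also $|\mA|\geq2$, since $\mu<0$. So for large $C$, with probability tending to $1$, no subword of length $C\log R$ occurs at two places in $\bw$. We assume both events occur.

Let $\pi$ be a path from $0$ to $(L,L)$ of score at least $S_0(z)-T$. Discard the run from the first to the last central block which $\pi$ meets. Let $\pi'$ be the part of $\pi$ from its entry into the first of these blocks to its exit from the last; if there are none, $\pi'$ is empty. Cut out $\pi'$, and cut $\pi$ once for each retained central block, all of which it misses. From the pieces other than $\pi'$, delete the at most $4\ell$ letters belonging to discarded blocks. This produces a division $\sigma$ with
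\[
  -T\leq S(\pi)-S_0(z)\leq U_\sigma-\operatorname{cost}(\pi')+C\ell.
\]
By \eqref{division}, $R_\sigma$ and the cost of $\pi'$ are at most $CT$. So $\pi'$ has at least $R-CT$ matches, in at most $CT$ runs. A run off the main diagonal has length at most $C\log R$. Hence $\pi$ uses at least $R-CT\log R>3R/4$ central steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Suppose the theorem fails, so that along some sequence $x\to\infty$ the probability is at least $e^{-\lambda x-o(x)}$. Fix $\ell$ large, and take $\ep=1/6$, $H=H_\ell$ and $\log n=\ell^{7/4}$. Then take $x$ large and $N=\lfloor Ax\rfloor$. Let $B(z)=(p(z)e^{\lambda x})^{1/2}$ if $z$ has disjoint paths $\pi_1,\pi_2$ of score at least $x$ and also
\begin{equation} \label{nobetter}
  M_{N,N}\leq x+\ep k/4,
\end{equation}
and let $B(z)=0$ otherwise. Since $k$ is of order $x$, \eqref{tails} shows that $e^{-o(N)}\leq\|B\|^2\leq(N+1)^4$. We paste along $\pi(z)=\pi_1$, with $\zeta=1/(A\max s)$. Splicing gives $F(z')^2\leq p(z')e^{\lambda M}$, where $M$ is the best local score in $z'$. So $\|F\|^2\leq(N+kL+1)^4$. If \eqref{orth} holds, then Lemmas \ref{paste} and \ref{bottle} give $\|F\|^2\geq n^{k/2}e^{-CRk}\geq e^k$, a contradiction. It remains to prove \eqref{orth}.

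Let $\Gamma'$ have more than $\ep k$ stray squares relative to $\Gamma$, and suppose $F_\Gamma(z')F_{\Gamma'}(z')>0$. Let $z$ be the pair left after deleting the squares of $\Gamma$, with its paths $\pi_1,\pi_2$. Each stray square contains a bottleneck. Its \emph{core} is the square spanned by the central blocks and the $\ell$ nearest blocks on each side. There are two cases.

First, the core may share a column with a square of $\Gamma$. As the two squares have the same side, the $\ell$ outermost blocks at one end then have all their columns in that square of $\Gamma$. The same applies to rows. We call such blocks \emph{hidden}.

Otherwise the core survives as a square in $z$. One of the paths, say $\pi_i$, uses at most half of its central steps. Suppose $\pi_i$ meets a noncentral block of the core on each side, at sites $u$ and $v$. Extend the part of $\pi_i$ between $u$ and $v$ to the corners of the bottleneck, using gaps in these two blocks and optimal paths in the blocks beyond them. The result scores less than $S_0-T$. Therefore rerouting $\pi_i$ from $u$ to $v$ through the intervening blocks gains at least $T-C\ell\geq1$. This can be done in different cores simultaneously, so by \eqref{nobetter} it occurs in at most $\ep k/4$ cores for each $i$. In every other surviving core, one of the paths misses $\ell$ noncentral blocks.

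Consequently, for some $i$ there is a set $\mS$ of noncentral blocks of stray squares, each hidden or missed by $\pi_i$, with
\[
  \ep k\ell/4\leq|\mS|\leq4k\ell.
\]
Make the cut in $\pi_i$ for each missed block in $\mS$, and let $v^{(1)},v^{(2)},\dots$ be the sizes of the pieces. Since $S(\pi_i)\geq x$, we have $F_\Gamma(z')\leq G(z')$, where $G$ is the product of a factor $CW^{1/2}$ for each piece, a factor $H$ for each square of $\Gamma$, and factors $p^{1/2}$ for the leftover columns and for the leftover rows. The function $G$ is determined by the start of $\pi_i$ and the $v^{(j)}$, and
\[
  \|G\|\leq\prod_jCZ(v^{(j)})^{1/2}.
\]
No group of $G$ meets both the columns and the rows of a block in $\mS$. There are at most $|\mS|+1$ pieces, so they have at most $2|\mS|$ incidences with the column intervals of these blocks, and as many with the row intervals. Each block meets at most six other groups. Now $F_{\Gamma'}$ is at most $B$ times the product of $V_\ell$ over all blocks of the squares of $\Gamma'$. So by Lemmas \ref{split} and \ref{opnorm},
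\begin{equation} \label{onecut}
  \langle G,F_{\Gamma'}\rangle\leq(N+1)^2e^{-ck\ell^2}\prod_jCZ(v^{(j)})^{1/2}.
\end{equation}

We must sum \eqref{onecut} over the $G$ which can arise. Since $\log n\gg\ell$, we cannot pay $\log n$ for each cut, and we reduce the entropy once more. Call a piece wide if both its sides exceed $L$. Each cut lies in one of the at most $2k$ column and row ranges of the cores. A wide piece is either the last piece or ends at the first cut in one of these ranges. So there are at most $2k+1$ wide pieces, and their sizes can be chosen in at most $\binom{N+2k+1}{2k+1}^2\leq n^{Ck}$ ways. For the other pieces, the bounds $Z(v)\leq1$ and $S(0,v)\leq C\min(v_1,v_2)-\delta|v_1-v_2|$ give
\[
  \sum_{v:\min(v_1,v_2)\leq L}Z(v)^{1/2}\leq CL^2.
\]
Summing also over the start of $\pi_i$, the number of pieces and the choice of which are wide, we obtain
\[
  \langle F_\Gamma,F_{\Gamma'}\rangle\leq(N+1)^4\exp\left(Ck\ell\log\ell+Ck\log n-ck\ell^2\right).
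\]
As $\log n$ and $R$ are $o(\ell^2)$, this and Lemma \ref{bottle} give \eqref{orth}.
\end{proof}

We now derive Lemmas \ref{intensity} and \ref{lln} from Theorem \ref{gap}. An \emph{alignment} $\gamma$ is a finite sequence of steps, each labeled with the letters it spans. It has a length $|\gamma|$, a score $S(\gamma)$, and a \emph{weight} $W_\theta(\gamma)=p(\gamma)e^{\theta S(\gamma)}$, which is multiplicative under concatenation. We write $W=W_\lambda$. Fix an ordering of the possible increments. The \emph{geodesic} of a pair is the lexicographically first of its optimal alignments, and $\mG$ is the set of geodesics, including the empty one. We identify a pair with its geodesic. Every segment of a geodesic is a geodesic, and from now on we allow only steps which belong to $\mG$.

A \emph{kink} is a couple $(\alpha,\beta)$ of nonempty geodesics such that $\alpha\beta$ shares only its endpoints with the geodesic on the same letters. Its length and weight are those of $\alpha\beta$. For any $\alpha,\beta\in\mG$, let $\alpha*\beta$ be the geodesic on the letters of $\alpha\beta$. Considering the last vertex of $\alpha$ and the first vertex of $\beta$ on $\alpha*\beta$, we see that $\alpha*\beta$ either equals $\alpha\beta$, or is obtained from it by replacing one kink at the junction with its geodesic.

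A \emph{bubble} is an alignment not in $\mG$, all of whose proper segments are in $\mG$. A bubble, divided after its first step, is a kink. A geodesic from $u$ to $v$, possibly empty, is a \emph{right obstacle} if $u^+\neq v$ but $w^+=v$ for all its later vertices $w$. This property depends on the geodesic and on the letters after $v$. \emph{Left obstacles} are defined symmetrically. By \eqref{hered}, an alignment is the geodesic of a peak if and only if it contains no bubble, begins with no left obstacle, and ends with no right obstacle.

\begin{lemma} \label{kinks}
The total weight of the kinks of length $j$, and the expected total weight of the obstacles of length $j$, are at most $Ce^{-cj}$. This holds for $|W_\theta|$, uniformly for $\operatorname{Re}\theta$ near $\lambda$.
\end{lemma}

\begin{proof}
For $|v|=j$, let $S^*$ be the maximum of $\min(S(\pi),S(\pi'))$ over disjoint paths such that $\pi$ runs from $0$ to $v$, and $\pi'$ starts at $0$ or ends at $v$. Then $S^*\leq S(0,v)\leq Cj$. By \eqref{tails}, the event $\{S^*\leq\ep_0j\}$ contributes at most $e^{-cj}$ to $Ee^{\lambda S^*}$. For large $A$, the event that a path of nonnegative score and length exceeding $Aj$ starts at $0$ or ends at $v$ contributes at most $Ce^{-j}$. Off these events both paths lie in a box of side $(2A+1)j$, and Theorem \ref{gap} applies at each level above $\ep_0j$. Hence $Ee^{\lambda S^*}\leq Ce^{-cj}$.

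A kink is determined by its letters and its junction, and its score is at most $S^*$. By \eqref{hered}, a right obstacle from $0$ to $v$ is disjoint from an optimal path from $0$ to $0^+$, so its score is also at most $S^*$. Left obstacles are similar. This proves the lemma for $\theta=\lambda$, and the rest follows from $|S(\gamma)|\leq C|\gamma|$.
\end{proof}

For $0<\operatorname{Re}\theta<\lambda$ define
\[
  \chi(\theta)=\sum_{\gamma\in\mG}W_\theta(\gamma)=\sum_vZ_\theta(v),\qquad
  \Psi(\theta)=\sum_{x\geq0}\big(\rho(x)-\rho(x+1)\big)e^{\theta x}.
\]
By Lemma \ref{basic} these converge, and $\chi(\theta)\to\infty$ as $\theta\uparrow\lambda$. Both are bounded in modulus by $\chi(\operatorname{Re}\theta)$.

\begin{lemma} \label{mero}
We have $\chi(\theta)\leq C/(\lambda-\theta)$ for $\lambda/2\leq\theta<\lambda$. Both $\chi$ and $\Psi$ extend meromorphically to a strip about the line $\operatorname{Re}\theta=\lambda$, and their poles on that line are simple.
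\end{lemma}

\begin{proof}
Take $\theta$ near $\lambda$, and fix $j$ large. By Lemma \ref{kinks}, the couples $(\alpha,\beta)\in\mG^2$ having a kink longer than $j$ at the junction contribute at most $\chi^2/2$ to $\chi^2$. For the other couples, $W_\theta(\alpha\beta)\leq W_\theta(\alpha*\beta)$, and the junction is within $j$ of a vertex of $\alpha*\beta$. Thus
\[
  \chi(\theta)^2\leq C\sum_{\gamma\in\mG}(|\gamma|+1)W_\theta(\gamma)\leq C\chi'(\theta)+C'\chi(\theta),
\]
the second inequality holding because the geodesics with $S(\gamma)\leq\ep_0|\gamma|$ contribute $O(1)$, by \eqref{tails}. So $-(1/\chi)'\geq c$ near $\lambda$, and integrating up to $\lambda$ gives the first assertion. It implies that any poles on the line are simple.

We prove the extension for $\Psi$; for $\chi$ one omits the obstacles. Call a bubble long if its length exceeds $j_0$, to be chosen, and short otherwise. There are finitely many short bubbles, so avoiding them requires only a finite memory. That is, there are transition matrices $U(\gamma)$ of a fixed finite size, with entries in $\{0,1\}$ and $U(\alpha\beta)=U(\alpha)U(\beta)$, such that $U(\gamma)=0$ if $\gamma$ contains a short bubble, and otherwise the first row of $U(\gamma)$ sums to $1$.

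Number the steps of an alignment $1,\dots,h$, and add positions $0$ and $h+1$ to stand for the letters before and after it. The long bubbles and obstacles, which we call \emph{flaws}, occupy intervals of positions; a left obstacle includes $0$ and a right obstacle includes $h+1$. There is at most one obstacle of each kind. A \emph{link} is a pair of consecutive positions. By inclusion--exclusion, the indicator that there is no flaw equals
\[
  \sum\prod_IJ(I),
\]
the sum being over partitions of $\{0,\dots,h+1\}$ into intervals $I$. Here $J(I)$ is the sum of $(-1)^{|\mathcal F|}$ over families $\mathcal F$ of flaws in $I$ which cover all the links of $I$.

We have $|J(I)|\leq1$. Indeed, regard the flaws as intervals of links. If one contains another, the families using the larger cancel in pairs, so it may be dropped. If one is empty, the sum is zero. Otherwise the first link lies in at most one interval, which must be used; we remove that interval and its links, and proceed by induction.

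If $I$ has a link and $J(I)\neq0$, take a minimal cover of the links by flaws, having lengths $j_1,j_2,\dots$ from left to right. Consecutive flaws overlap, and flaws of equal parity do not. One parity class carries at least half of $\sum_ij_i$, and to its members we apply Lemma \ref{kinks}. Each remaining stretch of $I$ lies in a flaw $i$ of the other class, and is a proper segment of it if that flaw is a bubble. So the stretch is a geodesic of length at most $j_i$, and such geodesics have total weight at most $(j_i+1)^2$. Hence, uniformly in a strip $|\operatorname{Re}\theta-\lambda|<2\ep_1$ not depending on $j_0$, the expected total absolute weight for given $j_1,j_2,\dots$ is at most
\[
  \prod_iC(j_i+1)^2e^{-cj_i}.
\]
All $j_i$ exceed $j_0$ except for those of obstacles, so this is summable when $j_0$ is large.

Sum $E(J)W_\theta U$ over the possible contents of an interval. Call the result $\Pi$, $\Pi_-$, $\Pi_+$ or $\Pi_0$, according as the interval contains neither outer position, only $0$, only $h+1$, or both. These matrices are analytic in the strip. Wherever the expansion converges absolutely, $\Psi$ is the sum of the first row of
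\begin{equation} \label{resolvent}
  \Pi_0+\Pi_-\sum_{i\geq0}\Pi^i\,\Pi_+=\Pi_0+\Pi_-(\mathrm{Id}-\Pi)^{-1}\Pi_+.
\end{equation}
We check absolute convergence on the line $\operatorname{Re}\theta=\lambda-\ep_1$. Let $\chi_1=\chi(\lambda-\ep_1)$, and let $\varrho$ be the total $W_{\lambda-\ep_1}$-weight of the alignments of two or more steps whose links are covered by long bubbles. For large $j_0$ we have $\varrho\chi_1\leq1/4$. An alignment without short bubbles is an alternating concatenation of geodesics and long bubbles, so such alignments have total weight at most $2\chi_1$. Applying this to the runs of single positions in a partition, we bound the expansion of each entry of $\sum_i\Pi^i$ by $\sum_i(2\chi_1)^{i+1}\varrho^i<\infty$. So \eqref{resolvent} holds on this line, with $\det(\mathrm{Id}-\Pi)\neq0$, and its right side supplies the extension.
\end{proof}

To locate the poles we pass to infinite geodesics. Let $\Omega$ be the set of infinite sequences $\omega=\omega_1\omega_2\cdots$ of steps whose initial segments $\omega_{\leq j}$ all lie in $\mG$. Let $\vartheta$ be the shift, and $[\alpha]$ the set of $\omega\in\Omega$ beginning with $\alpha$. Let $g(\gamma)$ be the probability that $\gamma$ ends with no right obstacle. Fix $\tau\in[0,2\pi)$, and choose a sequence $\theta\uparrow\lambda$ along which the limits
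\begin{align*}
  \nu[\alpha]&=\lim\chi(\theta)^{-1}\sum_{\beta:\alpha\beta\in\mG}W_\theta(\alpha\beta),\\
  \nu_\tau[\alpha]&=\lim\chi(\theta)^{-1}\sum_{\beta:\alpha\beta\in\mG}g(\alpha\beta)W_{\theta+i\tau}(\alpha\beta)
\end{align*}
exist for all $\alpha\in\mG$. Both expressions are bounded in modulus by $W_\theta(\alpha)$, and $\chi(\theta)\to\infty$. So by dominated convergence these limits define a probability measure $\nu$ and a complex measure $\nu_\tau$ on $\Omega$, with $\nu[\alpha]\leq W(\alpha)$ and $|\nu_\tau|\leq\nu$.

Let $e$ be a step and let $\alpha$ have $j$ steps. If $e\alpha$ and $\alpha\beta$ are in $\mG$ but $e\alpha\beta$ is not, then $e\alpha\beta$ begins with a bubble longer than $j$. If $e\alpha\beta\in\mG$, then $g(\alpha\beta)-g(e\alpha\beta)$ is the probability that it is a right obstacle. So by Lemma \ref{kinks}, the sum of $|\nu_\tau[e\alpha]-W_{\lambda+i\tau}(e)\nu_\tau[\alpha]|$ over such $\alpha$ with $e\alpha\in\mG$ tends to $0$ as $j\to\infty$, and similarly for $\nu$. It follows that for Borel $A\subset\{\omega:e\omega\in\Omega\}$,
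\begin{equation} \label{conformal}
  \nu(eA)=W(e)\nu(A),\qquad\nu_\tau(eA)=e^{i\tau S(e)}W(e)\nu_\tau(A).
\end{equation}

Let $a_j$ be the total weight of the geodesics with $j$ steps. Lemma \ref{mero} at $\theta=\lambda-1/j$ gives $\sum_{i\leq j}a_i\leq Cj$ for large $j$. Averaging the inequalities $a_j^{1/2}\leq(a_ia_{j-i})^{1/2}\leq(a_i+a_{j-i})/2$ over $i$, a device used in \cite{Hu19}, we get
\begin{equation} \label{bounded}
  a_j\leq C,\qquad\text{and hence}\qquad\nu\circ\vartheta^{-j}\leq C\nu.
\end{equation}

If $\alpha\in\mG$ and $\omega\in\Omega$ have no kink longer than $j$ at their junction, we say they \emph{join within $j$}. In that case some single modification of a stretch of length at most $j$ produces $\alpha*\omega_{\leq i}$ for infinitely many $i$, and so produces an element $\alpha*\omega$ of $\Omega$. Lemma \ref{kinks} gives the following. Suppose $\omega$ has law $\nu$, and $\alpha$ is independent of $\omega$, with $P(\alpha\text{ ends with }\beta)\leq bW(\beta)$ for all $\beta$. Then
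\begin{equation} \label{join}
  P(\alpha,\omega\text{ do not join within }j)\leq Cbe^{-cj}.
\end{equation}
Here the law of $\alpha$ may be any finite measure.

\begin{lemma} \label{ergodic}
Suppose $\phi$ is bounded and $\phi(\omega)=e^{i\tau S(\omega_1)}\phi(\vartheta\omega)$ for $\nu$-a.e.~$\omega$. If $\tau=0$ then $\phi$ is a.e.~constant. If $0<\tau<2\pi$ then $\phi=0$ a.e.
\end{lemma}

\begin{proof}
Let $\omega^0,\omega$ have law $\nu$, and let $\beta$ be a bottleneck with law $H_\ell^2/\|H_\ell\|^2\leq e^{CR}W$, all three independent. Let $\alpha=\omega^0_{\leq j}$. Form $\beta'$ by inserting a fixed pair at the center of $\beta$. This pair is either $(a,a)$ for some $a$, or consists of $h\in\{1,2\}$ copies, in the first word only, of a letter minimizing $s(a,a)$. Let $\sigma$ be $s(a,a)$ or $-\Delta-\delta h$, respectively. The law of $\beta'$ is also at most $e^{CR}W$.

Deleting the inserted letters turns the geodesic $\beta'$ into a path of score at least $S_0(\beta)-C$. So for large $\ell$, both geodesics use more than $3R/4$ of the original central steps, and they have a central step in common on each side of the center. Between these two steps, $\beta$ has cost zero. So does $\beta'$ in the first case, while in the second its cost is the least possible one, that of a single gap at the inserted letters. In both cases the two scores between these steps differ by $\sigma$.

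By \eqref{bounded} and Lemma \ref{kinks}, the probability of a kink longer than $\ell^2$ at the junction of $\alpha$ and $\beta$ is at most $e^{CR-c\ell^2}$. Since $\beta$ has a fixed size, the letters of $\alpha*\beta$ determine $\alpha$ and $\beta$, so the law of $\alpha*\beta$ is at most $e^{CR}W$. When there is no such kink, its number of steps is within $CL$ of $j$. So by \eqref{bounded}, we may apply \eqref{join} to $\alpha*\beta$ and $\omega$ with $b=CLe^{CR}$. The same holds for $\beta'$. Let $A$ be the event that all four junctions are free of kinks longer than $\ell^2$. Then $P(A)\to1$ as $\ell\to\infty$, uniformly in $j$.

On $A$ put $\ho=(\alpha*\beta)*\omega$ and $\ho'=(\alpha*\beta')*\omega$. Each is obtained from $\alpha\omega$ by replacing a stretch at the junction, and for given $\ell$ the old and new stretches range over a finite set. So by \eqref{conformal} their laws on $A$ are at most $C_\ell\nu$, uniformly in $j$. Both agree with $\omega^0$ in the first $j-\ell^2$ steps. Approximating $\phi$ in $L^1(\nu)$ by a function of finitely many steps, we get
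\begin{equation} \label{agree}
  E\big[|\phi(\ho)-\phi(\omega^0)|+|\phi(\ho')-\phi(\omega^0)|;A\big]\to0\quad\text{as }j\to\infty.
\end{equation}
If $\tau=0$, then $\phi(\ho)=\phi(\omega)$ a.s.~on $A$. Letting $j\to\infty$ and then $\ell\to\infty$ gives $\phi(\omega)=\phi(\omega^0)$ a.s., so $\phi$ is constant.

In general, the joins do not reach the central blocks. Before and after their two common central steps, $\ho$ and $\ho'$ are geodesics on the same letters. So their scores up to a common tail differ by $\sigma$, and $\phi(\ho')=e^{i\tau\sigma}\phi(\ho)$ a.s.~on $A$. If $0<\tau<2\pi$, then by \eqref{similar} we can choose the inserted pair so that $e^{i\tau\sigma}\neq1$, and \eqref{agree} gives $\phi=0$ a.e.
\end{proof}

\begin{proof}[Proof of Lemma \ref{intensity}]
Let $0<\tau<2\pi$. By \eqref{conformal}, Lemma \ref{ergodic} applies to $d\nu_\tau/d\nu$, so $\nu_\tau=0$. Let $f(\alpha)$ be the probability that $\alpha$ is a left obstacle. A geodesic $\gamma$ is that of a peak with probability $g(\gamma)(1-\sum_\alpha f(\alpha))$, the sum being over its initial segments. Lemma \ref{kinks} and dominated convergence give, along our sequence $\theta\uparrow\lambda$,
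\[
  \frac{\Psi(\theta+i\tau)}{\chi(\theta)}\to\nu_\tau(\Omega)-\sum_{\alpha\in\mG}f(\alpha)\nu_\tau[\alpha]=0.
\]
By Lemma \ref{mero}, $\Psi$ therefore has no pole at $\lambda+i\tau$. So as a power series in $e^\theta$, it extends analytically to a disc of radius greater than $e^\lambda$, except for at most a simple pole at $e^\lambda$. Subtracting this pole and applying Cauchy's estimates gives the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lln}]
Let $b_y=\sum_{z:S(z)=y}W(z)$. For $y<0$ we have $b_y\leq\chi(\lambda/2)$. Since $\chi(\theta)=\sum_yb_ye^{(\theta-\lambda)y}$, Lemma \ref{mero} shows that the remaining $b_y$ are bounded as well.

We have $0\leq\Theta(\gamma)\leq C|\gamma|$, since $Y$ may spell the second word of $\gamma$. If $\alpha\beta\in\mG$, then stopping $Y$ at the first success for $\alpha$ shows that $\Theta(\alpha\beta)\leq\Theta(\alpha)+\Theta(\beta)$. Removing a segment of length $j$ from either end of a geodesic increases $\Theta$ by at most $Cj$, as one sees by increasing $t$ in the definition. So such a removal changes $\Theta$ by at most $Cj$.

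By \eqref{bounded}, a weak limit point of the averages of the $\nu\circ\vartheta^{-j}$ is a shift-invariant probability measure $\nu^*\leq C\nu$. By Lemma \ref{ergodic}, invariant sets have $\nu$-measure $0$ or $1$, so $\nu^*$ is ergodic. Kingman's theorem \cite{Ki68} shows that $\Theta(\omega_{\leq j})/j$ and $S(\omega_{\leq j})/j$ converge $\nu^*$-a.s.~to constants. This event is invariant, so it also holds $\nu$-a.s. The second constant is at least $\ep_0$, by \eqref{tails} and the Borel--Cantelli lemma. Let $\eta$ be the ratio of the first constant to the second.

Give each geodesic $\alpha$ of score $y$ the mass $W(\alpha)$. Those ending with $\beta$ have mass at most $b_{y-S(\beta)}W(\beta)\leq CW(\beta)$, so \eqref{join} applies. Fix $j$, and let $\mathcal I_y(\omega)$ be the set of initial segments of $\omega$ with score within $Cj$ of $y$. On the event of joining within $j$, \eqref{conformal} shows that $\alpha*\omega$ has density at most $C_j|\mathcal I_y|$ with respect to $\nu$. Also
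\[
  \int|\mathcal I_y|^2\,d\nu\leq2\sum_{|y'-y|\leq Cj}\ \sum_{|y''|\leq2Cj}b_{y'}b_{y''}\leq C_j.
\]
Let $A_y$ be the set of $\omega$ for which some $\beta\in\mathcal I_y(\omega)$ has $|\Theta(\beta)-\eta y|>\ep y/2$. Then $\nu(A_y)\to0$. If $y$ is large, $|\Theta(\alpha)-\eta y|>\ep y$, and $\alpha,\omega$ join within $j$, then $\alpha*\omega\in A_y$. So by the Cauchy--Schwarz inequality, the mass of these $\alpha$ is at most $Ce^{-cj}+C_j\nu(A_y)^{1/2}$. Now let $y\to\infty$ and then $j\to\infty$.
\end{proof}

The count \eqref{reduced}, with cheap ordinary sites and expensive exceptional ones, resembles the count of approximate skeletons in \cite{Al11}, and the reflection \eqref{reflect} is also used there. Gaining entropy by inserting a pattern goes back to Kesten \cite{Ke63}. Theorem \ref{gap} plays the part of the mass gap in Ornstein--Zernike theory \cite{CC86}. In Lemma \ref{mero} we have adapted the bubble inequality for self-avoiding walk \cite{MS93} and the expansions of \cite{GJ79} and \cite{BS85}. The construction of $\nu$ follows Patterson \cite{Pa76}, and a truncation preceding the Chen--Stein bound appears, for alignments without gaps, in \cite{DKZ94}.

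\end{document}
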